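# The Bourgain–Spencer conjecture at arbitrary contrast, and its parabolic counterpart

Claude

*Autonomous unpublished manuscript*

**Abstract.** The ensemble average of the solution of a random divergence-form equation solves an exact equation whose coefficient is a convolution operator $\mathcal A$. For uniformly elliptic systems on $\mathbb R^d$ or $\mathbb Z^d$ with rapidly mixing coefficients, we prove that the kernel of $\mathcal A$ is $O(|x|^{-3d})$ and asymptotically homogeneous. The contrast is arbitrary. This proves the Bourgain–Spencer conjecture, including the endpoint exponent. The averaged solution has a homogenized expansion with error $\varepsilon^{2d}|\log\varepsilon|$, and we show that this rate is attained. For parabolic systems that mix in space and time, the kernel decays faster than every power, and the expansion holds to all orders.

## 1. Introduction

### 1.1 Setting

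Fix $d\ge2$, a number of equations $m\ge1$, $n=dm$, and $\lambda\in(0,1]$. We treat three cases together.

- **(E)** $X=\mathbb R^d$ and $L=\nabla^*a\nabla$, where $\nabla^*=-\operatorname{div}$.
- **(Z)** $X=\mathbb Z^d$ and $L=\nabla^*a\nabla$, where $\nabla$ is the forward difference. Integrals over $X$ are sums.
- **(P)** $X=\mathbb R^d\times\mathbb R$ and $L=\partial_t+\nabla^*a(x,t)\nabla$. Here $|(x,t)|=|x|+|t|^{1/2}$, and all dilations and degrees of homogeneity are parabolic.

Put $D=d$ in the elliptic cases (E), (Z), and $D=d+2$ in case (P). Let $Q(z)$ be the half-open unit cube with corner $z$, and write $\langle z\rangle=1+|z|$ and $g_z=g(\cdot-z)$.

A measurable field $a:X\to\mathbb C^{n\times n}$ is *admissible* if $\operatorname{Re}e^*ae\ge\lambda|e|^2$ and $|a|\le\lambda^{-1}$. We assume that $a$ is a random admissible field, that its law is invariant under all translations of $X$, and that it mixes as follows.

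**(M)** There is $p_0\ge0$ such that, for every $p$ and all bounded $E,E'\subset X$,
$$|\mathbb E[FF']-\mathbb EF\,\mathbb EF'|\le C_p(1+\operatorname{diam}(E\cup E'))^{p_0}(1+\operatorname{dist}(E,E'))^{-p}.$$
Here $F$ is any measurable functional with $|F|\le1$ and $|F(a)-F(a')|\le\|a-a'\|_{L^\infty(E)}$, and $F'$ is any such functional for $E'$.

This covers i.i.d. lattice fields, finite range of dependence, and $\alpha$-mixing with superpolynomial rate.

There is a bounded convolution operator $\mathcal A$ on $L^2(X;\mathbb C^n)$, recalled in Section 2, with the following property. If $Lu=-\nabla^*f$ with $f\in L^2$ deterministic, then
$$\mathbb E[a\nabla u]=\mathcal A\,\mathbb E[\nabla u].$$
Thus $\mathbb Eu$ solves the same equation with $a$ replaced by $\mathcal A$.

### 1.2 Previous results

The *Bourgain–Spencer conjecture* [DGL, D] asserts that, in the elliptic case and at any contrast, the symbol $\hat{\mathcal A}$ is of class $C^{2d-\eta}$ at the origin for all $\eta>0$. This gives a homogenized expansion of $\mathbb E\nabla u_\varepsilon$ with error $\varepsilon^{2d-\eta}$. Standard corrector theory stops at order $d/2$ [Gu]. Spencer also conjectured that $-3d$ is the optimal decay exponent of the kernel (see [KL]). The best results known to me are these.

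- **Small contrast $\delta$.** For i.i.d. lattice fields, Bourgain [B] proved decay $|x|^{-2d+\eta}$. Kim and Lemm [KL] improved this to $|x|^{-3d+C\delta}$. Duerinckx, Lemm and Pagano [DLP] extended it to mixing fields in the continuum.
- **Arbitrary contrast.** Duerinckx [D] reached accuracy $\varepsilon^{d-\eta}$ for Gaussian models, in a weaker norm. Conlon and Dabkowski [CD] recently obtained kernel decay $|x|^{-d-\beta}$ on the lattice, for some $\beta>0$.
- **Space-time coefficients.** Armstrong, Bordas and Mourrat [ABM] proved an algebraic rate of homogenization. Geng and Xu [GX] proved sharp first-order estimates under a spectral gap inequality. They point to the Bourgain–Spencer conjecture and to the difficulty of higher-order parabolic expansions.

### 1.3 New results

**Theorem A (elliptic systems).** In cases (E) and (Z) there is a smooth matrix function $H$ on $\mathbb R^d\setminus\{0\}$, homogeneous of degree $-3d$, with the following property. For every $\beta\in(0,1)$, all $x\in X$ with $|x|\ge1$, and all $f,g$ supported in $Q(0)$ with $L^2$ norm at most one,
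$$\Big|\langle g_x,\mathcal Af\rangle-\Big(\int g\Big)^*H(x)\int f\Big|\le C_\beta|x|^{-3d-\beta}.$$
In particular, $\|1_{Q(x)}\mathcal A1_{Q(y)}\|\le C\langle x-y\rangle^{-3d}$.

**Theorem B (parabolic systems).** In case (P), $\|1_{Q(z)}\mathcal A1_{Q(z')}\|\le C_p\langle z-z'\rangle^{-p}$ for every $p$.

**Corollary C.** The matrix $\hat{\mathcal A}(0)$ is the homogenized matrix $\bar a$. In case (P), $\hat{\mathcal A}\in C_b^\infty$. In the elliptic cases, $\hat{\mathcal A}\in C_b^{2d-\eta}$ for all $\eta\in(0,1)$, and as $\xi\to0$,
$$\hat{\mathcal A}(\xi)=\mathsf P(\xi)+\mathsf L(\xi)\log\frac1{|\xi|}+O(|\xi|^{2d}),\qquad \mathsf L(\xi)=\frac{(-1)^d}{(2d)!}\int_{S^{d-1}}(\xi\cdot\theta)^{2d}H(\theta)\,d\theta,\tag{1.1}$$
where $\mathsf P$ is a polynomial of degree less than $2d$.

In cases (E) and (P), let $\bar a_j$ be the differential operator whose symbol is the Taylor term of $\hat{\mathcal A}$ of degree $j$. Let $\bar L$ be $L$ with $a$ replaced by $\bar a$, and define
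$$\bar Lu_0=\operatorname{div}f,\qquad \bar Lu_j=\operatorname{div}\sum_{i=1}^j\bar a_i\nabla u_{j-i}.$$
Let $u_\varepsilon$ solve the equation with coefficient $a(\cdot/\varepsilon)$ and right side $\operatorname{div}f$, where $0<\varepsilon\le1/2$. Then
$$\Big\|\mathbb E\nabla u_\varepsilon-\sum_{j<2d}\varepsilon^j\nabla u_j\Big\|_{L^2}\le C\varepsilon^{2d}|\log\varepsilon|\,\|f\|_{H^{2d}}\quad\text{in case (E)},\tag{1.2}$$
$$\Big\|\mathbb E\nabla u_\varepsilon-\sum_{j<N}\varepsilon^j\nabla u_j\Big\|_{L^2}\le C_N\varepsilon^{N}\|f\|_{H^{N}}\quad\text{in case (P), for every }N.\tag{1.3}$$

**Theorem D (sharpness).** In an elliptic case with $m=1$, let $a=(1+\delta\sigma)I$. Assume that $\sigma$ is real, stationary, centered and of finite range of dependence, with $|\sigma|\le1$ and
$$c_\sigma:=\int\mathbb E[\sigma(0)\sigma(x)]\,dx\ne0.$$
For all $\delta\in(-1,1)$ outside a set with no accumulation point in $(-1,1)$, the polynomial $\xi\cdot\mathsf L(\xi)\xi$ is nonzero. For these $\delta$ we have $H\ne0$. In case (E), the left side of (1.2) is then of exact order $\varepsilon^{2d}|\log\varepsilon|$ for every $f\in H^{2d}$ with $\operatorname{div}f\neq0$.

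The endpoint bound and the asymptotics in Theorem A are new even at small contrast. We do not treat slowly decaying correlations, for which the exponents can change [DLP]. In particular, we make no claim under the spectral gap assumption of [GX] alone.

### 1.4 Method

To study the kernel at distance $R$, we first eliminate all scales below $\ell=R^\epsilon$ by an exact resolvent identity. This replaces $a-\bar a$ by an operator $U_\ell$ that is local at scale $\ell$. On low frequencies it has size $\ell^{-\alpha}$. Finitely many terms of the perturbation series in $U_\ell$ therefore give any prescribed polynomial accuracy in $R$, and these terms can be estimated one at a time. No infinite series has to be summed.

Several ideas come from elsewhere.

- The projection formula for $\mathcal A$ is due to Conlon–Naddaf and Sigal (see [DLP]).
- The long steps of irreducible paths were exploited in [B, KL].
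- The principle that coarse-graining reduces contrast is central to [AKM, AK].
- The operator $U_\ell$ is a regularized form of the homogenization commutator [DGO].
- The frequency-dependent mass, spanning-tree bounds and skeleton diagrams are standard in field theory [W, R].

The proof uses no result from quantitative homogenization.

Constants never depend on positions or on the variable scales $r,\ell$. They may depend on $d,m,\lambda$, on (M), on exponents and numbers of factors, and on one initial scale $r_0$ chosen in Section 4.

## 2. The effective operator and its regularization

The Fourier variable is $\zeta=(\xi,\tau)$, with $\tau=0$ in the elliptic cases. Derivatives in $\tau$ count twice. Let $\mathsf d(\xi):\mathbb C^m\to\mathbb C^n$ be the symbol of $\nabla$.

Fix a smooth even function $0\le\chi\le1$, equal to $1$ for $|\zeta|\le1/2$ and supported in $|\zeta|\le1$. Let $S_\ell$ be the multiplier with symbol $\chi(\frac\ell2\zeta)$. It equals $1$ for $|\zeta|\le1/\ell$.

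A *reference matrix* is a constant matrix $b$ with $\operatorname{Re}e^*be\ge\lambda|e|^2$ and $|b|\le\lambda^{-3}$. Put $V=a-b$. For $1\le\ell\le\infty$ define the multiplier
$$\hat\Gamma_\ell=\mathsf d\,\big(\ell^{-2}\chi(\ell\zeta)+i\tau+\mathsf d^*b\,\mathsf d\big)^{-1}\mathsf d^*,\qquad\hat\Gamma_\ell(0)=0.$$
For $\ell=\infty$ the first term is absent, and we write $\Gamma=\Gamma_\infty$. The inverse matrix has norm at most $C(\ell^{-2}+|\zeta|^2)^{-1}$, so these symbols are uniformly bounded.

Multipliers act on $L^2(X)$ and on $L^2(\Omega\times X)$. By the spectral theorem for translations, they also act on the space $\mathcal H$ of stationary fields with $\mathbb E|F|^2<\infty$. Write $P=\mathbb E$ and $P^\perp=1-P$. These projections commute with multipliers.

**Lemma 1.** Let $G=\Gamma_\ell$ on any of these three spaces, or $G=\Gamma_\ell P^\perp$ on $L^2(\Omega\times X)$. Then $\|(1+GV)^{-1}\|\le C$, and $F=(1+GV)^{-1}h$ satisfies
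$$\operatorname{Re}\langle F-h,aF-bh\rangle\le0.\tag{2.1}$$

*Proof.* At a fixed frequency, $g=\hat\Gamma_\ell f$ has the form $\mathsf du$ with $\mathsf d^*(f-bg)=(\ell^{-2}\chi+i\tau)u$. Hence $\operatorname{Re}g^*(f-bg)\ge0$. It follows that $\operatorname{Re}\langle Gf,f-bGf\rangle\ge0$ in each case.

If $F+GVF=h$, the choice $f=VF$ gives (2.1), and so $\lambda\|F-h\|\le\|Vh\|$. The same a priori bound holds with $V$ replaced by $sV$ for $0\le s\le1$. The method of continuity gives invertibility. ∎

If $h$ is deterministic and $\mathbb EF=h$, then (2.1) implies
$$\operatorname{Re}\langle h,aF\rangle\ge\lambda\|F\|^2\ge\lambda\|h\|^2,\qquad\|aF\|\le\lambda^{-3}\|h\|.\tag{2.2}$$

Define
$$U_\ell=V(1+\Gamma_\ell V)^{-1},\qquad T_\ell=V(1+\Gamma_\ell P^\perp V)^{-1},\qquad T=T_\infty,\qquad\mathcal A=b+PTP.$$
The operators $\mathsf T(G)=V(1+GV)^{-1}$ satisfy the resolvent identity
$$\mathsf T(G)-\mathsf T(G')=\mathsf T(G)(G'-G)\mathsf T(G')=\mathsf T(G')(G'-G)\mathsf T(G).\tag{2.3}$$
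The adjoint $U_\ell^*=V^*(1+\Gamma_\ell^*V^*)^{-1}$ has the same form as $U_\ell$, with time reversed.

For deterministic $h$ we have $\mathcal Ah=\mathbb E[aF]$, where $g=F-h$ is the unique solution of
$$Pg=0,\qquad g=-\Gamma(P^\perp aF-bg).$$
The relation $g=-\Gamma_\ell(q-bg)$ between two fields does not depend on $b$, because $\Gamma_\ell^{b'}=\Gamma_\ell^b-\Gamma_\ell^{b'}(b'-b)\Gamma_\ell^b$. Thus $\mathcal A$ is independent of $b$. In the elliptic cases it is the operator studied in [B, KL, DLP]. By (2.2), its symbol is bounded and uniformly elliptic.

Finally, the equation $Lu=-\nabla^*f$ reads $\nabla u=-\Gamma(V\nabla u+f)$. Applying $P^\perp$ gives $\mathbb E[a\nabla u]=\mathcal A\,\mathbb E\nabla u$. Therefore
$$\widehat{\mathbb E\nabla u}=-\mathsf G\hat f,\qquad\mathsf G=\mathsf d\,(i\tau+\mathsf d^*\hat{\mathcal A}\,\mathsf d)^{-1}\mathsf d^*.\tag{2.4}$$

## 3. Locality and averaging

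Let $1\le\ell<\infty$ and $w=w_{\ell,z}=1+|\cdot-z|/\ell$. A translation-covariant family of operators $Y(a)$ on $L^2(X)$ is *$\ell$-local* if, for all $z$, all real $s,t$, and all admissible $a,a'$,
$$\|w^sY(a)w^{-s}\|\le C_s,\qquad\|w^s(Y(a)-Y(a'))w^{-t}\|\le C_{s,t}\|w^{s-t}(a-a')\|_\infty.$$
Sums, products and adjoints preserve this property. Local operators extend to polynomially weighted $L^2$ spaces, so they act on constants.

A random variable $F(a)$ is *$\ell$-localized at $z$* if
$$|F|\le C,\qquad|F(a)-F(a')|\le C_p\|w_{\ell,z}^{-p}(a-a')\|_\infty\quad\text{for all }p.$$
Suppose that $Y$ is $\ell$-local and that $\|w_{\ell,x}^pg\|+\|w_{\ell,y}^pf\|\le C_p$ for all $p$. The definitions give
$$\langle g,Yf\rangle\text{ is $\ell$-localized at }x,\qquad|\langle g,Yf\rangle|\le C_pw_{\ell,x}(y)^{-p}.\tag{3.1}$$

**Lemma 2.** The operators $S_\ell$, $\Gamma_\ell$, $U_\ell$ and $PT_\ell P$ are $\ell$-local.

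*Proof.* This is clear for $S_\ell$ and $V$. Measure lengths in units of $\ell$. Then $|\partial^\mu\hat\Gamma_\ell|\le C_\mu\langle\zeta\rangle^{-|\mu|}$. A dyadic partition in frequency writes $\Gamma_\ell$ as a strongly convergent sum of convolutions with kernels $k_j$, $j\ge0$, where
$$|k_j(z)|\le C_p2^{jD}(1+2^j|z|)^{-p}.\tag{3.2}$$

For $\eta\le1$, let $\rho=\min(1+\eta|\cdot-z|,M)^s$. Then
$$|\rho(x)/\rho(y)-1|\le C_s\eta|x-y|\langle x-y\rangle^{|s|}.$$
Young's inequality and summation over $j$ give $\|\rho\Gamma_\ell\rho^{-1}-\Gamma_\ell\|\le C_s\eta$.

The weight commutes with $V$ and $P$. For small $\eta=\eta(s)$, Lemma 1 and a Neumann series therefore bound $\rho(1+GV)^{-1}\rho^{-1}$, for both $G=\Gamma_\ell$ and $G=\Gamma_\ell P^\perp$. Letting $M\to\infty$ proves the first locality bound.

The second bound is trivial for deterministic operators. For $U_\ell$ it follows from
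$$(1+\Gamma_\ell V)^{-1}-(1+\Gamma_\ell V')^{-1}=(1+\Gamma_\ell V)^{-1}\Gamma_\ell(a'-a)(1+\Gamma_\ell V')^{-1}.\qquad∎$$

On stationary fields, the weighted extension of $\Gamma_\ell$ agrees with its spectral definition, since this holds for each $k_j$. The two meanings of $U_\ell e$, for a constant vector $e$, therefore agree.

**Lemma 3.** If $F_i$ is $\ell$-localized at $z_i$ for $1\le i\le k$, then the joint cumulant satisfies
$$|\kappa(F_1,\dots,F_k)|\le C_{k,p}(1+\operatorname{diam}\{z_i\}/\ell)^{-p}.$$

*Proof.* We may assume that the diameter $\rho$ is at least $\ell$. Split the points into two nonempty groups at distance at least $\rho/k$. In $F_i$, replace $a$ by $I$ outside the ball of radius $\rho/(3k)$ about $z_i$. This changes $F_i$ by $O((\rho/\ell)^{-p})$.

By (M), every mixed moment of the modified variables factorizes over the two groups, up to $O(\rho^{-p})$. The cumulant is a polynomial in these moments, and it vanishes when they factorize. ∎

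Tile $X$ by boxes $Q_j$ of size comparable to $r\ge1$, and choose $z_j\in Q_j$. If $F_j$ is $r$-localized at $z_j$ and the numbers $c_j\ge0$ are summable, then
$$\Big\|\sum_jc_j(F_j-\mathbb EF_j)\Big\|_{L^p(\Omega)}\le C_p\Big(\sum_jc_j^2\Big)^{1/2}.\tag{3.3}$$
To see this, take real and imaginary parts. For $k\ge2$, Lemma 3 and the arithmetic-geometric mean inequality bound the $k$-th cumulant of the sum by $C_k\sum c_j^k\le C_k(\sum c_j^2)^{k/2}$. Now expand the even moments in cumulants.

Let $\psi_\ell$ be the kernel of $S_\ell$, and put $\varphi_z=\ell^{D/2}\psi_\ell(\cdot-z)$. Then $\|w_{\ell,z}^p\varphi_z\|\le C_p$.

**Lemma 4.** Let $Y$ be $r$-local with $1\le r\le\ell$. For a unit vector $e$ and a deterministic $h$ with $\|h\|_{L^2}\le1$,
$$\big\|\langle h,Y(\varphi_ze)-\varphi_z\mathbb E[Ye]\rangle\big\|_{L^p(\Omega)}\le C_p\,r/\ell,\tag{3.4}$$
$$\big\|\,\|Y(\varphi_ze)\|_{L^2(X)}^2\big\|_{L^p(\Omega)}\le C_p\big(\|Ye\|_{\mathcal H}^2+r/\ell\big).\tag{3.5}$$

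*Proof.* Write $\varphi=\varphi_z$ and $w_j=w_{\ell,z}(z_j)$. Locality and the smoothness of $\varphi$ give
$$\|Yf\|_{L^2(Q_j)}\le Cr^{D/2}\|w_{r,z_j}^{-D-1}f\|_\infty,\qquad|\varphi-\varphi(z_j)|\le C\frac r\ell\,\ell^{-D/2}w_j^{-D}w_{r,z_j}^{D+1}.$$
On $Q_j$, write
$$Y(\varphi e)-\varphi Ye=Y\big((\varphi-\varphi(z_j))e\big)-(\varphi-\varphi(z_j))Ye.$$
Summing the squared norms over $j$ gives the deterministic bound $\|Y(\varphi e)-\varphi Ye\|_{L^2}\le Cr/\ell$.

Split the integrals $\langle h,\varphi Ye\rangle$ and $\|\varphi Ye\|^2$ over the boxes. Both take the form $\sum c_jF_j$ of (3.3), with
$$c_j=(r/\ell)^{D/2}w_j^{-D}\|h\|_{L^2(Q_j)}\quad\text{and}\quad c_j=(r/\ell)^Dw_j^{-2D},$$
respectively. In both cases $\sum c_j^2\le C(r/\ell)^D\le C(r/\ell)^2$. Their means are $\langle h,\varphi\,\mathbb E[Ye]\rangle$ and $\|\varphi\|^2\|Ye\|_{\mathcal H}^2$. ∎

## 4. The renormalized perturbation is small

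Let $F_\ell=(1+\Gamma_\ell V)^{-1}I\in\mathcal H$, defined column by column. Since $\hat\Gamma_\ell(0)=0$, we have $\mathbb EF_\ell=I$, and $g=F_\ell-I$ solves $g=-\Gamma_\ell(aF_\ell-bg)$. So $F_\ell$ does not depend on $b$. By (2.2), $a_\ell=\mathbb E[aF_\ell]$ is a reference matrix.

The field $F_\infty-I$ is the usual corrector gradient, and $\bar a=a_\infty$ is the homogenized matrix. The symbols $\hat\Gamma_\ell$ converge boundedly and pointwise to $\hat\Gamma$, so $\Gamma_\ell\to\Gamma$ strongly on $\mathcal H$. By Lemma 1, $F_\ell\to F_\infty$ and $a_\ell\to\bar a$.

**Proposition 5.** Take $b=\bar a$. There is $\alpha>0$ such that, for all $\ell\ge1$, $z\in X$, $p<\infty$, unit vectors $e$, and deterministic $h$ with $\|h\|_{L^2}\le1$,
$$\|\langle h,U_\ell\varphi_ze\rangle\|_{L^p(\Omega)}+\|\langle h,U_\ell^*\varphi_ze\rangle\|_{L^p(\Omega)}\le C_p\ell^{-\alpha}.$$

*Proof.* For any reference matrix $b$, define
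$$\nu_\ell(b)=\|S_\ell U_\ell I\|_{\mathcal H}+\|S_\ell U_\ell^*I\|_{\mathcal H},\qquad\omega(\ell)=\nu_\ell(a_\ell).$$
We have $U_\ell I=(a-b)F_\ell$, with an analogous formula for the adjoint. Hence $\nu_\ell$ is uniformly Lipschitz in $b$. Taking the mean gives $|a_\ell-b|\le\nu_\ell(b)$. Consequently
$$\omega(\ell)+|a_\ell-b|\le C\nu_\ell(b).\tag{4.1}$$

*Step 1: $\omega(\ell)\to0$.* Take $b=\bar a$. For fixed $r$, (3.3) shows that $S_\ell U_rI\to a_r-\bar a$ in $\mathcal H$ as $\ell\to\infty$. Thus
$$\limsup_{\ell\to\infty}\|S_\ell U_\ell I\|_{\mathcal H}\le C\|F_\infty-F_r\|_{\mathcal H}+C|a_r-\bar a|.$$
Let $r\to\infty$. The adjoint is treated in the same way, using $\mathbb E[U_r^*I]=(\mathbb E[U_rI])^*$. Now apply (4.1).

*Step 2: comparison of two scales.* Let $r\le\ell$. The bounded multiplier $\Theta=\Gamma_\ell-\Gamma_r$ is supported in $|\zeta|\le1/r$, so $\Theta=S_r\Theta=\Theta S_r$. Using (2.3) once and then twice gives
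$$U_\ell=U_r-U_\ell\Theta\,S_rU_r=U_r-U_rS_r(\Theta-\Theta U_\ell\Theta)S_rU_r.\tag{4.2}$$
Apply (3.4) to $U_r$, and (3.5) to $S_rU_r$ and $S_rU_r^*$. The first identity in (4.2) gives
$$\|\langle h,U_\ell\varphi_ze\rangle\|_{L^p(\Omega)}\le C_p\big(\nu_r(b)+(r/\ell)^{1/2}\big),\tag{4.3}$$
and the same bound holds for $U_\ell^*$.

Next choose $b=a_r$, so that $\mathbb E[U_rI]=0$. The second identity and the Cauchy–Schwarz inequality give
$$\|\langle\varphi_xe',U_\ell\varphi_ye\rangle\|_{L^2(\Omega)}\le C\big(\omega(r)^2+r/\ell\big).$$
By (3.1), the left side is also at most $C_pw_{\ell,x}(y)^{-p}$. Moreover,
$$e'^*(S_\ell U_\ell e)(x)=\ell^{-D}\int\langle\varphi_xe',U_\ell\varphi_ye\rangle\,dy,$$
and similarly for the adjoint. Interpolate between the two bounds and integrate. With (4.1), this yields
$$\omega(\ell)+|a_\ell-a_r|\le C\big(\omega(r)^2+r/\ell\big)^{9/10}.\tag{4.4}$$

*Step 3: iteration.* Put $\theta(r)=\max(\omega(r),r^{-1/4})$. For $\ell=r^{3/2}$, the right side of (4.4) is at most $C\theta(r)^{9/5}$. Hence there is $c_0\in(0,1/2)$ such that $\theta(r)<c_0$ implies
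$$\theta(r^{3/2})\le\theta(r)^{3/2},\qquad|a_{r^{3/2}}-a_r|\le\theta(r)^{3/2}.$$
By Step 1 we can fix $r_0$ with
$$\theta(r_0)<c_0.\tag{4.5}$$

Put $r_{j+1}=r_j^{3/2}$, and define $\alpha_0\in(0,1/4)$ by $c_0=r_0^{-\alpha_0}$. Then $\theta(r_j)\le r_j^{-\alpha_0}$. Summing the increments gives $|\bar a-a_{r_j}|\le Cr_j^{-\alpha_0}$, and so $\nu_{r_j}(\bar a)\le Cr_j^{-\alpha_0}$.

For $\ell\ge r_0^2$, choose $r_j\in[\ell^{1/3},\ell^{1/2}]$ and use (4.3). This proves the claim with $\alpha=\alpha_0/3$. For $\ell<r_0^2$ it follows from Lemma 1. ∎

## 5. Diagrams

From now on $b=\bar a$. Fix an integer $\ell\ge1$ and **measure lengths in units of $\ell$**, by a unitary rescaling. The lattice becomes $\ell^{-1}\mathbb Z^d$, with mass $\ell^{-d}$ at each point. All constants are uniform in $\ell$. Write
$$U=U_\ell,\qquad S=S_\ell,\qquad\Delta=\Gamma-\Gamma_\ell=S\Delta S.$$

### 5.1 Lines

A *line of order $j\ge1$* is a scalar kernel whose symbol is a product of $j$ entries of $\hat\Delta$ or $\hat\Delta^*$.

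In the elliptic cases, call a function $\gamma$ *$M$-regular with tail $\gamma^0$* if $\gamma^0$ is homogeneous of degree $-d$, has $C^1$ norm at most $M$ on the unit sphere, and
$$|\gamma(z)|\le M\langle z\rangle^{-d}\ \text{ for all }z,\qquad|\gamma(z)-\gamma^0(z)|\le M|z|^{-d-1}\ \text{ for }|z|\ge1.$$

**Lemma 6.** Every line is $O(\langle z\rangle^{-D})$. In the elliptic cases it is $C$-regular, with a smooth tail independent of $\ell$. In case (P), for $z=(x,t)$,
$$|\Delta(z)|\le C_p\big((1+t_+^{1/2})/\langle z\rangle\big)^p.\tag{5.1}$$

*Proof.* Let $\hat\Gamma^0$ be the continuum version of $\hat\Gamma$. It is homogeneous of degree zero and smooth away from $0$. On $|\zeta|\le2$, both $\hat\Gamma_\ell$ and $\hat\Gamma-\hat\Gamma^0$ satisfy $|\partial^\mu(\cdot)|\le C_\mu|\zeta|^{1-|\mu|}$. For the first, use that it is smooth and vanishes at $0$. For the second, use that the lattice and continuum gradients agree to first order.

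The symbol of a line is therefore $\hat Ss^0+s'$. Here $s^0$ is the corresponding product for $\hat\Gamma^0$, and $s'$ is supported in $|\zeta|\le2$ and satisfies the bounds just stated. By dyadic decomposition, the kernel of $s'$ is $O(\langle z\rangle^{-D-1})$. Away from $0$, the kernel $\gamma^0$ of $s^0$ is smooth and homogeneous of degree $-D$. The kernel of $\hat Ss^0$ is bounded and equals $\gamma^0+O(|z|^{-p})$ for $|z|\ge1$. This proves the first two claims.

In case (P), (3.2) gives $\Delta(z)=\Gamma(z)+O(|z|^{-p})$ for $|z|\ge1$. There $\Gamma(x,t)=1_{t>0}\,t^{-D/2}\Psi(x/\sqrt t)$, where $\hat\Psi=\mathsf d\,e^{-\mathsf d^*\bar a\mathsf d}\mathsf d^*$ is a Schwartz function. This gives (5.1). ∎

### 5.2 A graph estimate

Consider a finite multigraph with $v$ vertices and at most $k$ oriented edges. For a nonempty proper set $\mathcal S$ of vertices, let $c(\mathcal S)$ be the number of edges between $\mathcal S$ and its complement.

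A *configuration* assigns a position to each vertex. Let $z_e$ be the difference of the positions at the ends of $e$, and put $\Phi=\prod_e\langle z_e\rangle^{-D}$. Integrals below are over the positions that are not fixed.

**Lemma 7.** Assume that $c(\mathcal S)\ge2$ for all $\mathcal S$.

(a) Fix one vertex. For $\rho\ge0$, the integral of $\Phi$ over configurations of diameter at least $\rho$ is at most $C(1+\rho)^{-D}\log^v(2+\rho)$.

(b) Fix two distinct vertices $B_-,B_+$ at $x$ and $0$. Assume that $c(\mathcal S)$ is odd whenever $\mathcal S$ separates them. Then $\int\Phi\le C\langle x\rangle^{-3D}\log^v(2+|x|)$.

(c) In the elliptic cases, assume in addition to (b) that $c(\mathcal S)\ge4$ whenever $\mathcal S$ contains neither $B_-$ nor $B_+$. If the functions $\gamma_e$ are $M$-regular with $M\ge1$, then
$$\int\prod_e\gamma_e(z_e)=h(x)+O(M^k|x|^{-3d-1}),\qquad|x|\ge1.$$
Here $h$ is a linear combination of products $\gamma^0_e(\pm x)\gamma^0_{e'}(\pm x)\gamma^0_{e''}(\pm x)$, with coefficients $O(M^k)$.

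*Proof.* The case $v=1$ is trivial. For each configuration choose a minimal spanning tree for the lengths $\langle z_e\rangle$, breaking ties in a fixed way. Let $t_1\ge t_2\ge\cdots$ be its edge lengths.

Deleting a tree edge $e$ defines a cut. By minimality, all other edges in this cut are non-tree edges at least as long as $e$. In particular, the longest non-tree edge has length at least $t_1$.

(a) Fix the tree and a dyadic range $t\le t_1<2t$, where necessarily $t\gtrsim1+\rho$. Use the tree edge vectors as integration variables. Each contributes at most $C\log(2t)$, and the longest non-tree edge contributes $t^{-D}$. Sum over $t$ and over trees.

(b) Put $R=\langle x\rangle$. The tree path from $B_-$ to $B_+$ contains an edge $e_*$ of length at least $R/v$. The other tree edge vectors are free coordinates. Suppose that $j\ge1$ non-tree edges have length $\gtrsim R$. The range $t\le t_1<2t$ then contributes at most $CR^{-D}R^{-(j-1)D}t^{-D}\log^v(2t)$. Summing over dyadic $t\gtrsim R$, such configurations contribute at most
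$$CR^{-(j+1)D}\log^v(2R).\tag{5.2}$$
The cut of $e_*$ has at least three edges, so we can always take $j=2$.

(c) By multilinearity we may take $M=1$, and by (b) we may assume $|x|\ge2$. For $\mathcal S$ containing $B_-$ but not $B_+$, let $O_{\mathcal S}$ be the set of configurations with $\mathcal S$ within distance $|x|/4$ of $x$ and its complement within distance $|x|/4$ of $0$. These sets are disjoint.

Consider a configuration outside every $O_{\mathcal S}$ with $c(\mathcal S)=3$. There are two cases.

- If $t_2\ge|x|/(4v)$, delete the two longest tree edges. The values of $c$ on the three components sum to at least $10$. Hence at least five edges join different components. Each has length at least $t_2$, and at least three are non-tree edges.
- If $t_2<|x|/(4v)$, or if $v=2$, deleting the longest tree edge leaves two components of diameter less than $|x|/4$. The configuration lies in $O_{\mathcal S}$, where $\mathcal S$ is the component of $B_-$. So $c(\mathcal S)\ge5$, which gives four non-tree edges of length at least $|x|/2$.

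By (5.2), these configurations contribute $O(R^{-4d}\log^v(2R))=O(R^{-3d-1})$.

Now let $c(\mathcal S)=3$. If $\mathcal S=\mathcal S_1\sqcup\mathcal S_2$ with $B_-\in\mathcal S_1$ and $\mathcal S_2\neq\emptyset$, the number of edges between the two parts is
$$\tfrac12\big(c(\mathcal S_1)+c(\mathcal S_2)-3\big)\ge2.$$
Thus (a) applies to the subgraph on $\mathcal S$, and likewise to the subgraph on its complement. Since $d\ge2$, their integrals converge even with an extra factor $1+\text{diameter}$.

On $O_{\mathcal S}$, replace the three crossing factors by $\gamma_e^0(\pm x)$. Their product changes by at most $C|x|^{-3d-1}(1+\rho_1+\rho_2)$, where $\rho_1,\rho_2$ are the diameters of the two sides. Then extend the integral to all configurations. This has the same cost, because $\rho_1+\rho_2\ge|x|/4$ outside $O_{\mathcal S}$. The remaining integrals over the two sides do not depend on $x$. Summing over $\mathcal S$ proves (c). ∎

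### 5.3 Chains

A *chain* is an operator
$$\mathcal C=P\,Y_0\,G_1P^\perp Y_1\cdots G_kP^\perp Y_k\,P,\qquad k\ge1,$$
with $Y_i\in\{U,U^*\}$ and $G_i\in\{\Delta,\Delta^*,\Delta\Delta^*\}$. It is a convolution operator on $L^2(X)$.

Let $f,g$ satisfy $\|\langle\cdot\rangle^pf\|+\|\langle\cdot\rangle^pg\|\le C_p$ for all $p$. Since $G_i=SG_iS$, the quantity $\langle g_x,\mathcal Cf_y\rangle$ is a finite sum, over matrix indices, of integrals
$$\int\mathbb E[W_0P^\perp W_1\cdots P^\perp W_k]\prod_{i=1}^k\gamma_i(y_{i-1}-x_i)\,dy_{i-1}\,dx_i.\tag{5.3}$$
Here $x_0=x$ and $y_k=y$, the $\gamma_i$ are lines, and each $P^\perp$ acts on everything to its right. The scalar variables are
$$W_i=\langle\varphi_{x_i}e_i,Y_i\varphi_{y_i}e_i'\rangle$$
for coordinate vectors $e_i,e_i'$, except that $g_x$ replaces $\varphi_{x_0}e_0$ and $f_y$ replaces $\varphi_{y_k}e_k'$.

By (3.1), $W_i$ is localized at $x_i$ and is $O(\langle x_i-y_i\rangle^{-p})$. Since $\langle z\rangle^{-D}\in L^q$ for all $q>1$, Young's inequality shows that (5.3) converges absolutely. Each $W_i$ contains at least one $\varphi$, so Proposition 5 gives $\|W_i\|_{L^p(\Omega)}\le C_p\ell^{-\alpha}$.

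Call a partition $\pi$ of $\{0,\dots,k\}$ *irreducible* if no interval $\{0,\dots,i\}$ with $i<k$ is a union of blocks. Then, as in [Le],
$$\mathbb E[W_0P^\perp W_1\cdots P^\perp W_k]=\sum_{\pi\text{ irreducible}}\ \prod_{B\in\pi}\kappa_B,\qquad\kappa_B=\kappa(W_i:i\in B).\tag{5.4}$$
Indeed, expand each $P^\perp=1-P$ and write all moments in terms of cumulants. A partition that can be cut at exactly $s$ places receives the coefficient $(1-1)^s$.

The cumulant $\kappa_B$ is a translation-invariant function of the points $(x_i,y_i)_{i\in B}$. Let $\rho_B$ be one plus their diameter. Interpolating between the moment bound, the decay in $x_i-y_i$, and Lemma 3 gives
$$|\kappa_B|\le C_p\ell^{-\alpha|B|/2}\rho_B^{-p}.\tag{5.5}$$

Let $I_\pi(x-y)$ be the contribution of $\pi$ to (5.3). In the elliptic cases, let $\mathcal V_k$ be the span of the products $\gamma_1^0(\pm x)\gamma_2^0(\pm x)\gamma_3^0(\pm x)$ of tails of lines of order at most $k$. This finite-dimensional space does not depend on $\ell$.

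**Proposition 8.** Let $\pi$ be irreducible.

(i) $|I_\pi(z)|\le C\ell^{-\alpha(k+1)/2}\langle z\rangle^{1-3D}$. Consequently, $\|\mathcal C\|\le C\ell^{-\alpha(k+1)/2}$.

(ii) In the elliptic cases, if all $G_i=\Delta$, then $I_\pi(z)=h_\pi(z)+O(|z|^{-3d-1})$ for $|z|\ge1$. Here $h_\pi\in\mathcal V_k$ has bounded coefficients.

(iii) In case (P), if all $G_i=\Delta$, then $|I_\pi(z)|\le C_p\langle z\rangle^{-p}$ for all $p$.

*Proof.* Form a graph whose vertices are the blocks of $\pi$. Its $i$-th edge joins the blocks of $i-1$ and $i$. Loops give bounded factors, and we omit them from the graph.

The edges form a walk through all vertices, from the block $B_-\ni0$ to the block $B_+\ni k$. Thus $c(\mathcal S)\ge1$, and $c(\mathcal S)$ is odd exactly when $\mathcal S$ separates $B_-$ from $B_+$. Irreducibility excludes $c(\mathcal S)=1$.

Choose one of the points of each block as its position. Use $x$ for $B_-$, and $y$ for $B_+$ if $B_+\ne B_-$. The cumulants depend only on the relative coordinates within blocks. With $\rho=\max_B\rho_B$, the argument of each line is $z_e+u_e$, where $u_e$ depends only on these coordinates and $|u_e|\le2\rho$.

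(i) Each line is at most $C\rho^D\langle z_e\rangle^{-D}$. If $B_-\ne B_+$, integrate the positions using Lemma 7(b), and then the relative coordinates using (5.5). If $B_-=B_+$, use Lemma 7(a) and $\rho_{B_-}\ge\langle x-y\rangle$. In that case $I_\pi$ decays faster than every power. The operator bound follows from Schur's test over unit cubes.

(ii) We may assume $B_-\neq B_+$. Call an interval in $\{1,\dots,k-1\}$ *closed* if it is a union of blocks. Delete all indices that belong to a closed interval, and let $\pi'$ be the remaining partition.

The partition $\pi'$ is irreducible. It has no closed interval, since filling the deleted gaps in one would give a closed interval of $\pi$. Its graph therefore satisfies the hypothesis of Lemma 7(c). Indeed, a vertex set avoiding $B_\pm$ with $c(\mathcal S)=2$ is visited during a single interval, which would be closed.

Each deleted gap splits into $s\ge1$ consecutive intervals on which $\pi$ is irreducible. Integrate all variables in the gap. Since scalar convolutions commute, the two neighbouring indices are then joined by a kernel
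$$\gamma*E,\qquad E=E_1*\cdots*E_s.$$
Here $\gamma$ is a line of order $s+1$, and each $E_j$ is either a diagram as in (i) or a single expectation $\mathbb EW_i$. Hence $|E(z)|\le C\langle z\rangle^{1-3d}$. Since $d\ge2$,
$$\int\langle z\rangle|E|\le C,\qquad\int_{|z|>R}|E|\le CR^{-d-1}\quad(R\ge1/2).$$
Split $\int\gamma(z-y)E(y)\,dy$ at $|y|=|z|/2$. These bounds show that $\gamma*E$ is $C$-regular, with tail $\gamma^0\int E$.

Shifting a $C$-regular kernel by $u_e$ gives a $C\rho^{d+1}$-regular kernel with the same tail. Apply Lemma 7(c) to the graph of $\pi'$, and integrate the relative coordinates using (5.5). This proves (ii).

(iii) Let $t_i$ be the time component of $z_i=y_{i-1}-x_i$. Put
$$s_i=\langle z_i\rangle/(1+(t_i)_+^{1/2}),\qquad\mu=\max(\rho,s_1,\dots,s_k).$$
By (5.1) and (5.5), the integrand is $O(\mu^{-p})$ for every $p$. Also $t_i\ge-\mu^2$ for all $i$.

For each $i$, irreducibility gives indices $j<i\le j'$ in a common block. Therefore $|\sum_{j<q\le j'}t_q|\le C\mu^2$. The lower bounds on the other $t_q$ now give $t_i\le C\mu^2$, and so $\langle z_i\rangle\le C\mu^2$.

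All points of the diagram thus lie within distance $C\mu^2$ of $x$. The integrand decays faster than every power of their diameter, and integration proves (iii). ∎

In the elliptic cases, say that a bounded convolution operator $K$ *has tail* $h$ if $h$ is a smooth matrix function, homogeneous of degree $-3d$, and
$$\Big|\langle g_x,Kf\rangle-\Big(\int g\Big)^*h(x)\int f\Big|\le C|x|^{-3d-1}\tag{5.6}$$
for $|x|\ge1$ and all $f,g$ supported in $Q(0)$ with norm at most one. By (3.1), deterministic local operators have tail zero.

**Lemma 9.** A chain with all $G_i=\Delta$ has a tail with entries in $\mathcal V_k$. If $K_1,K_2$ have tails $h_1,h_2$, then $K_1K_2$ has tail $h_1\hat K_2(0)+\hat K_1(0)h_2$. Bounds remain uniform in $\ell$.

*Proof.* For compactly supported $f,g\in L^2$, Proposition 8(ii) gives
$$\langle g_x,\mathcal Cf\rangle=h[g,f](x)+O(|x|^{-3d-1}).$$
This determines $h[g,f]$ uniquely. It is therefore sesquilinear, locally bounded in $L^2$, and unchanged when either $f$ or $g$ is translated. A locally bounded translation-invariant linear functional is integration against a constant. Hence $h[g,f]=(\int g)^*h\int f$.

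For products, write
$$\langle g_x,K_1K_2f\rangle=\sum_{z\in\mathbb Z^d}\langle K_1^*g_x,1_{Q(z)}K_2f\rangle.$$
We may take $|x|\ge2$. For $|z|\le|x|/3$, the summand is
$$\Big(\int g\Big)^*h_1(x)\int_{Q(z)}K_2f+O\big(|x|^{-3d-1}\langle z\rangle^{1-3d}\big).$$
Since $\int K_2f=\hat K_2(0)\int f$, these terms give the first part of the tail, up to $O(|x|^{-3d-1})$. The terms with $|z-x|\le|x|/3$ give the second part. The rest sum to $O(|x|^{-5d})$. ∎

## 6. Proofs of Theorems A and B and Corollary C

### 6.1 A finite expansion

We remain in units of $\ell$. By (2.3), $T=T_\ell-T_\ell\Delta P^\perp T$. For every $N\ge1$, iteration gives the exact identity
$$\mathcal A=\bar a+\sum_{k<N}(-1)^kP(T_\ell\Delta P^\perp)^kT_\ell P+(-1)^NP(T_\ell\Delta P^\perp)^NTP.\tag{6.1}$$
Again by (2.3), $T_\ell=U+U\Gamma_\ell PT_\ell=U+T_\ell\Gamma_\ell PU$. Substituting the second formula into the first gives
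$$T_\ell=U+UPJPU,\qquad J=\Gamma_\ell+\Gamma_\ell(PT_\ell P)\Gamma_\ell.\tag{6.2}$$
The operator $J$ is deterministic, and it is local by Lemma 2.

Put $\Lambda_k=P(U\Delta P^\perp)^k$ and $\Sigma_k=\Lambda_kUP$. Then $\Sigma_0=\mathbb EU$ is local, and $\Sigma_k$ is a chain for $k\ge1$. For $k\ge1$, the operator $\Lambda_k\Lambda_k^*$ is a chain with $2k$ random factors. Proposition 8(i) gives
$$\|\Lambda_k\|+\|\Sigma_k\|\le C_k\ell^{-\alpha k/2}.$$

Insert (6.2) into (6.1). The operator $P(T_\ell\Delta P^\perp)^N$ becomes a sum of $2^N$ products
$$\Sigma_{k_1}J\cdots\Sigma_{k_j}J\Lambda_{k_{j+1}},\qquad k_1+\dots+k_{j+1}=N.$$
Since $T$ is bounded by Lemma 1, we obtain
$$\|\mathcal A-\mathcal B_{\ell,N}\|\le C_N\ell^{-\alpha N/2}.\tag{6.3}$$
Here $\mathcal B_{\ell,N}$ is $\bar a$ plus a finite sum of products $\Sigma_{k_1}J\Sigma_{k_2}\cdots J\Sigma_{k_j}$ with $\sum k_i<N$.

### 6.2 Proof of Theorem B

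By Proposition 8(iii) and (3.1), each factor in these products decays faster than every power between unit cubes. Products inherit this property. In the original units, for $|z|\ge\ell$,
$$\|1_{Q(z)}\mathcal A1_{Q(0)}\|\le C_{N,p}(\ell/|z|)^p+C_N\ell^{-\alpha N/2}.$$
Take $\ell=\lceil|z|^{1/2}\rceil$, and choose $p$ and $N$ large. Bounded distances are covered by the boundedness of $\mathcal A$. ∎

### 6.3 Proof of Theorem A

By Lemma 9, $\mathcal B_{\ell,N}$ has a tail $h_\ell$ with entries in $\mathcal V_N$, with bounds uniform in $\ell$. Return to the original units. For $f,g$ as in the theorem and $|x|\ge\ell$, (5.6) and (6.3) give
$$\Big|\langle g_x,\mathcal Af\rangle-\Big(\int g\Big)^*\ell^{2d}h_\ell(x)\int f\Big|\le C_N(\ell/|x|)^{3d+1}+C_N\ell^{-\alpha N/2}.\tag{6.4}$$

Put $\epsilon=(1-\beta)/(3d+1)$, and fix $N$ with $\epsilon\alpha N/2\ge3d+1$. For dyadic $R\ge1$, take $\ell=\lceil R^\epsilon\rceil$ and write $H_R=\ell^{2d}h_\ell$. The right side of (6.4) is then $O(R^{-3d-\beta})$ for $|x|\ge R$.

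Comparing the estimates for $R$ and $2R$ gives
$$|H_R(x)-H_{2R}(x)|\le CR^{-3d-\beta}\qquad(x\in X,\ 2R\le|x|\le4R).$$
The gradients of both functions on this annulus are $O(\ell^{2d}R^{-3d-1})=O(R^{-3d-\beta})$. So the bound holds on the whole annulus in case (Z) as well.

By homogeneity, $|H_R-H_{2R}|\le CR^{-\beta}$ on the unit sphere. Thus $H_R$ converges to a matrix $H$ with entries in $\mathcal V_N$, and $|H_R-H|\le CR^{-\beta}$ on the sphere. Using (6.4) with $R\le|x|<2R$ proves the theorem. The estimate determines $H$ uniquely, so $H$ does not depend on $\beta$. ∎

### 6.4 Proof of Corollary C

Fix a frequency $\zeta_0$ and let $\phi(z)=1_{Q(0)}(z)e^{i\zeta_0\cdot z}$. The matrix function $K(z)=\langle\phi_z,\mathcal A\phi\rangle$ has Fourier transform $|\hat\phi|^2\hat{\mathcal A}$. The factor $|\hat\phi|^2$ is smooth and at least $1/2$ on a neighbourhood of $\zeta_0$ of fixed size. The decay of $K$ therefore gives the stated regularity of $\hat{\mathcal A}$, uniformly in $\zeta_0$.

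Take $N=1$ in (6.3). Then $\mathcal B_{\ell,1}=\bar a+\Sigma_0+\Sigma_0J\Sigma_0$ and $\hat\Sigma_0(0)=a_\ell-\bar a\to0$. All these symbols are continuous, so $\hat{\mathcal A}(0)=\bar a$.

For (1.1), take $\zeta_0=0$, so that $K(x)=H(x)+O(|x|^{-3d-\beta})$. In $\int K(x)e^{-i\xi\cdot x}dx$, subtract from the exponential its Taylor polynomial of degree $2d-1$. The region $|x|>1/|\xi|$ then contributes $O(|\xi|^{2d})$. On $|x|\le1/|\xi|$, the remainder of the exponential is
$$\frac{(-1)^d}{(2d)!}(\xi\cdot x)^{2d}+O\big((|\xi||x|)^{2d+1}\big).$$
This region contributes $\mathsf L(\xi)\log(1/|\xi|)+O(|\xi|^{2d})$. Dividing by $|\hat\phi|^2$, which is smooth and equals $1$ at $0$, gives (1.1).

By (2.4) and scaling, $\widehat{\mathbb E\nabla u_\varepsilon}(\zeta)=-\mathsf G(\varepsilon\zeta)\hat f(\zeta)$. The symbol
$$\mathsf G=\big(1+\hat\Gamma(\hat{\mathcal A}-\bar a)\big)^{-1}\hat\Gamma$$
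is bounded. In case (E), a Neumann series gives, near $0$,
$$\mathsf G=\sum_{j<2d}\mathsf G_j-\hat\Gamma\mathsf L\hat\Gamma\log\frac1{|\xi|}+O(|\xi|^{2d}).\tag{6.5}$$
Here $\mathsf G_j$ is homogeneous of degree $j$, and $-\mathsf G_j\hat f=\widehat{\nabla u_j}$. Since $\mathsf G$ is bounded, for all $\xi\neq0$,
$$\Big|\mathsf G-\sum_{j<2d}\mathsf G_j\Big|\le C|\xi|^{2d}\log(2+1/|\xi|).$$
Plancherel's theorem gives (1.2). In case (P), the same argument gives $|\mathsf G-\sum_{j<N}\mathsf G_j|\le C_N|\zeta|^N$, and (1.3) follows. ∎

## 7. Proof of Theorem D

Allow complex $\delta$ with $|\delta|<1$. On compact subsets of the disc, the fields $(1+\delta\sigma)I$ are uniformly admissible and satisfy (M) uniformly. With $b=I$ we have $\|\Gamma\|\le1$, so
$$\mathcal A_\delta=I+\sum_{k\ge0}(-1)^k\delta^{k+1}P(\sigma\Gamma P^\perp)^k\sigma P$$
is holomorphic in the disc.

For fixed $r_0$, the quantity $\omega(r_0)$ is continuous in $\delta$, by Lemma 1 and the resolvent identity. Hence (4.5) is an open condition, and the constants in Theorem A are locally uniform in $\delta$.

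The holomorphic functions $|x|^{3d}\langle1_{Q(x)},\mathcal A_\delta1_{Q(0)}\rangle$ are thus locally bounded. They converge to $H_\delta(\theta)$ as $x\to\infty$ with $x/|x|\to\theta$. By Vitali's theorem, $H_\delta(\theta)$ is holomorphic, and its Taylor coefficients are the limits of theirs.

We compute the coefficient of $\delta^4$ by applying (5.4) to the values of $\sigma$. In the continuum, first mollify the kernel of $\Gamma$ and then pass to the strong limit. Partitions with a singleton vanish because $\mathbb E\sigma=0$. The remaining irreducible partitions are
$$\{0,1,2,3\},\qquad\{0,3\}\{1,2\},\qquad\{0,2\}\{1,3\}.$$
The first two vanish for large $|x|$, by the finite range of dependence. With $c(y)=\mathbb E[\sigma(0)\sigma(y)]$, the third contributes
$$-\int c(x_0-x_2)\,c(x_1-x_3)\,\Gamma(x_0-x_1)\Gamma(x_1-x_2)\Gamma(x_2-x_3),$$
integrated over $x_0\in Q(x)$, $x_3\in Q(0)$ and $x_1,x_2\in X$. The three arguments of $\Gamma$ are $\pm x+O(1)$, and
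$$\Gamma(x)=|S^{d-1}|^{-1}|x|^{-d}(I-d\,\theta\otimes\theta)+O(|x|^{-d-1}),\qquad\theta=x/|x|.$$
The coefficient of $\delta^4$ in $H_\delta(\theta)$ is therefore
$$-c_\sigma^2|S^{d-1}|^{-3}\Big(I-\big(1+(d-1)^3\big)\theta\otimes\theta\Big).$$

On the sphere, $\int\theta_1^{2d+2}=\frac{2d+1}{3d}\int\theta_1^{2d}$. For $d\ge2$ we have $(1+(d-1)^3)\frac{2d+1}{3d}>1$. So the holomorphic function
$$\delta\mapsto\int_{S^{d-1}}\theta_1^{2d}(H_\delta)_{11}(\theta)\,d\theta$$
has a nonzero fourth Taylor coefficient, and its zeros do not accumulate in the disc. Away from these zeros, $\xi\cdot\mathsf L(\xi)\xi$ is nonzero at the first coordinate vector. In particular $H\ne0$.

Finally, in case (E), return to $b=\bar a$. By (6.5) and dominated convergence,
$$\frac{\mathbb E\nabla u_\varepsilon-\sum_{j<2d}\varepsilon^j\nabla u_j}{\varepsilon^{2d}|\log\varepsilon|}$$
converges in $L^2$ to the field with Fourier transform
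$$\frac{\xi\cdot\mathsf L(\xi)\xi}{(\xi\cdot\bar a\xi)^2}\,(\xi\cdot\hat f)\,\xi.$$
A nonzero polynomial is nonzero almost everywhere. This field is therefore nonzero whenever $\operatorname{div}f\ne0$. ∎
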